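\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\T{{\mathcal T}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}
\def\V{{\mathcal V}}
\def\L{{\mathrm L}}
\def\N{{\mathrm N}}
\def\MF{{\mathcal{MF}}}
\def\Tree{{\mathbb T}}
\def\Mod{{\mathrm{Mod}}}
\def\Def{{\mathrm{Def}_B^A(f)}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The components of a deformation space of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adam Epstein attached to a rational map $f:(\P^1,A)\to(\P^1,B)$ with $A\subseteq B$ a deformation space $\Def$ of dimension $|B-A|$. Hironaka and Koch found that it has infinitely many components when $f$ is quadratic and $A$ is a superattracting cycle of period $4$. We determine all deformation spaces of dimension one. Each is a disjoint union of disks. There are infinitely many disks if $f$ has an obstruction, in a topological sense modeled on Thurston's, and there is exactly one otherwise. The first alternative holds for bicritical maps of every degree and every period $n\ge4$. We also prove that unobstructed deformation spaces of any dimension are contractible.
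\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $f:\P^1\to\P^1$ be a rational map of degree $d\ge2$. When the postcritical set of $f$ is finite, pulling back complex structures defines a self-map of a Teichm\"uller space. Thurston showed that this map has exactly one fixed point, unless $f$ is of \emph{Latt\`es type}, meaning that its orbifold has signature $(2,2,2,2)$. He also showed that for a topological branched cover, the existence of a fixed point is decided by certain systems of curves, now called obstructions \cite{dh}. We show that obstructions also decide the topology of the one-dimensional spaces that replace the fixed point when $f$ is allowed to vary.

\subsection{The deformation space}
Throughout the paper, $f$ is not of Latt\`es type, and $A\subseteq B\subseteq\P^1$ are finite sets such that $|A|\ge3$ and $B$ contains $f(A)$ and the critical values of $f$. There are a pullback map $\sigma_f:\T_B\to\T_A$ and a forgetful map $\sigma_A^B:\T_B\to\T_A$ between the Teichm\"uller spaces. The \emph{deformation space} is
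\[
\Def:=\{\tau\in\T_B\;|\;\sigma_f(\tau)=\sigma_A^B(\tau)\}.
\]

\begin{theorem}[A. Epstein, \cite{adam}]\label{epstein}
The space $\Def$ is a complex submanifold of $\T_B$ of dimension $|B-A|$.
\end{theorem}

\noindent Epstein asked whether $\Def$ is contractible. The answer is no.

\begin{theorem}[E. Hironaka and S. Koch, \cite{hk}]\label{hkthm}
Let $f$ be quadratic, let $A$ be a cycle of period $4$ containing exactly one critical point, and let $B$ consist of $A$ and the critical values. Then $\Def$ has infinitely many components.
\end{theorem}

\noindent Independently, Firsova, Kahn and Selinger \cite{fks} found quadratic maps of every period $n\ge4$ for which $\Def$ is not contractible. Hironaka \cite{eko} showed that in period $4$ even the closure of $\Def$ in the augmented Teichm\"uller space is disconnected. She asked for other disconnected examples, and for a necessary and sufficient condition for connectedness \cite[Problem 1.1]{eko}.

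\subsection{Obstructions}
A simple closed curve is \emph{essential} if it is neither trivial nor peripheral. For a curve $e$ in $\P^1-B$, let $[e]$ be its class in $\P^1-A$, and call $e$ \emph{$A$-essential} if $[e]$ is essential. For an essential class $\alpha$ in $\P^1-A$, set
\[
t_{\alpha e}:=\sum_{\tilde e}\frac1{\deg(f:\tilde e\to e)},
\]
the sum being over the components $\tilde e$ of $f^{-1}(e)$ in the class $\alpha$. A \emph{Thurston multicurve} is a multicurve $\Gamma$ in $\P^1-B$ whose curves are $A$-essential with distinct classes, and whose matrix $(t_{[e']e})_{e',e\in\Gamma}$ has spectral radius at least $1$. An \emph{obstruction} is the analogous object with a measured foliation in place of the multicurve (Definition~\ref{obs}). The notion is purely topological, and every Thurston multicurve yields an obstruction. When $A\ne B$, a rational map can be obstructed.

\begin{theorem}[Main Theorem]\label{main}
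Suppose that $|B-A|=1$. Then every component of $\Def$ is biholomorphic to the unit disk. There are infinitely many components if $f$ has an obstruction, and there is exactly one if it does not.
\end{theorem}

\noindent This solves Hironaka's problem in dimension one. One half of the criterion holds in all dimensions.

\begin{theorem}\label{contractible}
If $f$ has no obstruction, then $\Def$ is contractible.
\end{theorem}

\noindent We do not know whether the converse holds when $|B-A|\ge2$.

\subsection{Two families of rational maps}
The first family extends Theorem~\ref{hkthm} to all degrees and periods. The bound on $n$ is sharp, since $\Def=\T_B$ when $|A|=3$.

\begin{theorem}\label{bicritical}
Let $f$ be a rational map of degree $d\ge2$ with exactly two critical points. Let $A$ be a cycle of period $n\ge4$ containing exactly one of them, and let $B$ consist of $A$ and the critical values. Then $\Def$ is a disjoint union of infinitely many disks.
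\end{theorem}

\noindent For $d=2$ this covers every map in $\mathrm{Per}_n(0)^*$, whether or not that curve is irreducible. The second family behaves in the opposite way. It includes the cubic polynomials with a periodic critical point.

\begin{theorem}\label{poly}
Let $f$ be a polynomial. Suppose that $\infty\in A$, that $f(A)\subseteq A$, and that every cycle in $A$ contains a critical point. Then $\Def$ is contractible.
\end{theorem}

\noindent The proof of Theorem~\ref{main} has three independent parts. First, an obstruction determines a map from $\T_B$ to a tree, and $\Def$ avoids the preimage of one point. Translates of this wall cut $\Def$ into infinitely many pieces. Second, a winding number defined with Teichm\"uller maps shows that every simple loop in $\Def$ bounds a disk. Third, when there is no obstruction, compact families in $\T_B$ can be pushed into $\Def$ by decreasing the distance from $\sigma_A^B(\tau)$ to $\sigma_f(\tau)$.

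\begin{remark}
For quadratic maps with a periodic critical point, Rees \cite{rees} made a deep study of the inclusion of rational maps into branched covers, in which Levy cycles are central. Her theorem that this inclusion is injective on fundamental groups corresponds to simple connectivity of the components, so that assertion should be credited to her for those maps. Together with \cite{fks}, it also points to their disconnectedness. The map $\Theta$ of Section~\ref{contr} is a version of her pullback map. We do not use her results. The estimates of Section~\ref{contr} build on \cite{dh}. The trees of Section~\ref{walls} appear, for multicurves, in \cite{kls}; see \cite{kp} for recent work on forgetting punctures of measured foliations.
\end{remark}

\noindent{\bf Outline.} Section~\ref{prelims} fixes notation and defines obstructions. Section~\ref{walls} constructs walls, Section~\ref{winding} shows that components are disks, and Section~\ref{contr} proves Theorem~\ref{contractible}. Theorems~\ref{main}, \ref{bicritical} and \ref{poly} are proved in Section~\ref{proofs}. Appendix~\ref{app} contains an estimate for Teichm\"uller maps.

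\section{Preliminaries}\label{prelims}

\noindent If $|A|=3$, then $\Def=\T_B$ and there are no obstructions. So we assume that $|A|\ge4$. We abbreviate $\sigma:=\sigma_f$ and $\pi:=\sigma_A^B$.

\subsection{The pullback map}
A point $\tau\in\T_B$ is represented by a homeomorphism $\phi:\P^1\to X$ onto a Riemann sphere. There are a homeomorphism $\psi:\P^1\to Y$ representing $\sigma\tau$ and a holomorphic map $F:Y\to X$ with $F\circ\psi=\phi\circ f$. We suppress the markings, and regard $B$ as a subset of $X$ and $f^{-1}(B)\supseteq A$ as a subset of $Y$. When $\tau\in\Def$, we identify $(Y,A)$ with $(X,A)$.

Both $\sigma$ and $\pi$ are $1$-Lipschitz for the Teichm\"uller distance $\dist=\frac12\log K$. The cotangent space at $\tau$ is the space $Q(X,B)$ of quadratic differentials that are holomorphic except for simple poles in $B$, with the $L^1$ norm. A nonzero differential has at least four poles. The coderivative of $\pi$ is the inclusion, and that of $\sigma$ is $F_*$.

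\begin{lemma}\label{rigid}
If $\tau\in\Def$ and $q\in Q(X,A)$ satisfies $F_*q=q$, then $q=0$.
\end{lemma}
\begin{proof}
Otherwise $\|F_*q\|=\|q\|$ forces $F^*q=d\cdot q$. Then $F$ is of Latt\`es type, and its postcritical set consists of the poles of $q$ \cite[\S3]{dh}. These lie in $A$, so $f$ has the same orbifold signature as $F$, contrary to our assumption.
\end{proof}

For $\tau\in\T_B$ and $x\in\T_A$, apply to $\tau$ the Teichm\"uller map from $\pi\tau$ to $x$, carrying the points of $B-A$ along. We call the result $\tau^x\in\T_B$ the \emph{transport} of $\tau$ to $x$. It depends continuously on $(\tau,x)$, and
\begin{equation}\label{transport}
\pi(\tau^x)=x,\qquad \dist(\tau,\tau^x)=\dist(\pi\tau,x).
\end{equation}

\subsection{The liftables}
We use the notation of \cite{hk}. The pure mapping classes that lift through $f$ to homeomorphisms fixing $A$ pointwise form a subgroup $\L_f\subseteq\Mod_B$ of finite index. There are a lifting homomorphism $\Phi_f:\L_f\to\Mod_A$ and a forgetful homomorphism $\Phi_A^B:\Mod_B\to\Mod_A$, for which $\sigma$ and $\pi$ are equivariant. An element on which they agree therefore preserves $\Def$.

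The quotient $\W:=\T_B/\L_f$ is a finite cover of the moduli space $\M_B$, so it is an affine variety. The maps $\sigma$ and $\pi$ descend to algebraic maps $\W\to\M_A$. By path lifting, each component of $\Def$ is a covering space of a connected component of the equalizer of these two maps \cite{hk,eko}.

\subsection{Measured foliations}\label{mf}
Let $\MF_B$ be the space of measured foliations on $\P^1-B$, and let $\iota$ denote intersection number. We use the following facts.
\begin{enumerate}
\item Each $\lambda\in\MF_B$ is the vertical foliation of a unique $q\in Q(X,B)$, which depends continuously on $\tau$ \cite{hm}. The extremal length is $\Ext_\tau(\lambda)=\|q\|$.
\item The differential of $\tau\mapsto\Ext_\tau(\lambda)$ is a universal nonzero multiple of $q$ \cite{g}.
\item $\Ext_\tau(\lambda)=\sup_e\iota(\lambda,e)^2/\Ext_\tau(e)$, over essential curves $e$ \cite{gm}.
\item $\Ext_{\tau'}(\lambda)\ge e^{-2\dist(\tau,\tau')}\Ext_\tau(\lambda)$. For $\lambda\neq0$, equality holds exactly when $\tau'$ is on the Teichm\"uller ray from $\tau$ that contracts $\lambda$ \cite{k}.
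\end{enumerate}
A foliation is a sum of disjoint \emph{components}, each a weighted curve or a minimal foliation of a subsurface. They correspond to the cylinders and minimal domains of $q$.

\subsection{Obstructions}
Call $\lambda\in\MF_B$ \emph{taut} if it has a representative whose one-pronged singularities all lie in $A$. That representative defines a class $\lambda_A\in\MF_A$, which is nonzero if $\lambda$ is. A weighted multicurve of $A$-essential curves is taut.

For $\mu\in\MF_{f^{-1}(B)}$ and a curve $\alpha$ in $\P^1-A$, let $\iota_A(\mu,\alpha)$ be the infimum of $\iota(\mu,\alpha')$ over closed curves $\alpha'$ in $\P^1-f^{-1}(B)$ that are homotopic to $\alpha$ in $\P^1-A$. Each component $\lambda_s$ of $f^*\lambda\in\MF_{f^{-1}(B)}$ covers a component of $\lambda$ with some degree $d_s$.

\begin{definition}\label{obs}
An \emph{obstruction} is a nonzero taut $\lambda\in\MF_B$ for which there are weights $w_s\ge0$ such that
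\begin{enumerate}
\item $\sum d_sw_s^2\le1$, the sum being over the $\lambda_s$ that cover any given component of $\lambda$, and
\item $\iota_A(\sum_s w_s\lambda_s,\alpha)\ge\iota(\lambda_A,\alpha)$ for every essential curve $\alpha$ in $\P^1-A$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{multi}
If $f$ has a Thurston multicurve, then it has an obstruction.
\end{lemma}
\begin{proof}
Pass to a sub-multicurve $\{e_j\}$ whose matrix $T$ is irreducible with spectral radius $\rho\ge1$. Choose positive vectors with $Tm=\rho m$ and $uT=\rho u$, and set $\lambda=\sum m_j\sqrt{u_j}\,e_j$. If $\lambda_s$ covers $e_j$ and has class $[e_i]$, put $w_s=\sqrt{u_i/u_j}/(\rho d_s)$. Put $w_s=0$ in all other cases. The sum in (1) is $(uT)_j/(\rho^2u_j)=1/\rho$. The total weight of $\sum w_s\lambda_s$ in the class $[e_i]$ is $\sqrt{u_i}\,(Tm)_i/\rho=m_i\sqrt{u_i}$, which gives (2).
\end{proof}

\section{Walls}\label{walls}

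\noindent In this section $B=A\cup\{v\}$, and $\lambda$ is an obstruction. We prove that $\Def$ has infinitely many components.

\begin{proposition}\label{julia}
For all $\tau\in\T_B$, we have $\Ext_{\sigma\tau}(\lambda_A)\le\Ext_\tau(\lambda)$.
\end{proposition}
\begin{proof}
Let $q\in Q(X,B)$ represent $\lambda$, so that $F^*q$ represents $f^*\lambda$. Give $Y$ the conformal metric that equals $w_s|F^*q|^{1/2}$ on the domain of $\lambda_s$. By condition (1), its area is at most $\|q\|$. By condition (2), every curve in the class $\alpha$ has length at least $\iota(\lambda_A,\alpha)$. Hence $\Ext_{\sigma\tau}(\alpha)\ge\iota(\lambda_A,\alpha)^2/\|q\|$ for all $\alpha$. Now apply fact (3) of Section~\ref{mf}.
\end{proof}

\subsection{A map to a tree}
Identify $\Pi:=\ker\Phi_A^B$ with $\pi_1(\P^1-A,v)$ by point pushing. Lift a taut representative of $\lambda$ to the universal cover of $\P^1-A$. Let $\Tree$ be the dual $\mathbb R$-tree, and let $p\in\Tree$ be the image of the base lift of $v$.

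We recall the standard properties of the action of $\Pi$ on $\Tree$ \cite{cm}, \cite[Chapter 11]{kap}. It is minimal, so $\Tree$ is the union of the axes of hyperbolic elements. There are two axes with no common end. Stabilizers of nondegenerate arcs are cyclic or trivial. The tree of any other representative of $\lambda_A$ is identified with $\Tree$ by a unique equivariant isometry.

For $\tau\in\T_B$, let $q_\tau\in Q(X,A)$ represent $\lambda_A$. Its dual tree is $\Tree$, so the base lift of $v\in X$ determines a point $U(\tau)\in\Tree$. The map $U:\T_B\to\Tree$ is $\Pi$-equivariant.

\begin{lemma}\label{U}
The map $U$ is continuous. If $U(\tau)=p$, then the vertical foliation of $q_\tau$ represents $\lambda$ in $\MF_B$.
\end{lemma}
\begin{proof}
For $g\in\Pi$, the distance from $U(\tau)$ to $gU(\tau)$ is the infimum of the transverse measures, for $q_\tau$, of the loops at $v$ in the class $g$. This is continuous in $\tau$ because $q_\tau$ is. So the distance from $U(\tau)$ to any axis is continuous.

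Given $y\in\Tree$, translate a suitable axis far in both directions along an axis through $y$. This gives axes $\ell_1,\ell_2$ lying in different directions from $y$. For every $y'\in\Tree$, we then have
\[
\dist(y,y')=\max_{j=1,2}\bigl(\dist(y',\ell_j)-\dist(y,\ell_j)\bigr).
\]
Continuity follows.

The foliation of $q_\tau$ is obtained from our representative of $\lambda$ by Whitehead moves and isotopies relative to $A$ \cite{flp}. Carry $v$ along during these moves. We find that $\lambda$ is represented by the foliation of $q_\tau$, with the extra marked point moved to a position in the universal cover that lies over $p$. If $U(\tau)=p$, this position is joined to the base lift of $v$ by a chain of leaf segments, possibly passing through zeros and punctures. Sliding the marked point along the chain changes no intersection number, because a curve can be pushed ahead of it at arbitrarily small cost in transverse measure.
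\end{proof}

\begin{proposition}\label{wall}
The wall $U^{-1}(p)$ is disjoint from $\Def$.
\end{proposition}
\begin{proof}
Suppose that $\tau$ lies in both. By Lemma~\ref{U}, the differential $q=q_\tau$ represents $\lambda$ on $(X,B)$ and $\lambda_A$ on $(Y,A)=(X,A)$. So equality holds at $\tau$ in Proposition~\ref{julia}, and the two sides have the same differential there. By fact (2), $F_*q=q$. This contradicts Lemma~\ref{rigid}.
\end{proof}

\subsection{Translating the wall}
The group $\N_f:=\Pi\cap\ker\Phi_f$ preserves $\Def$. It is normal in $\Pi_f:=\Pi\cap\L_f$, which has finite index in $\Pi$.

\begin{lemma}\label{axis}
Some hyperbolic element of $\N_f$ has $p$ on its axis.
\end{lemma}
\begin{proof}
The group $\L_f$ contains a free abelian group of rank $|B|-3$, while $\Mod_A$ has cohomological dimension $|A|-3$. So $\ker\Phi_f$ contains some $h\ne1$. Conjugation by $h$ is a nontrivial automorphism of the free group $\Pi$. Roots in $\Pi$ are unique, so it moves some $g\in\Pi_f$. Then $1\ne[h,g]\in\N_f$. As a nontrivial normal subgroup of the nonabelian free group $\Pi_f$, the group $\N_f$ is not cyclic.

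The groups $\Pi_f$ and $\Pi$ have the same axes. So $\Pi_f$ acts minimally and fixes no end. If $\N_f$ had no hyperbolic element, it would fix a unique end or a point of the completion of $\Tree$. The first case is impossible by normality. In the second case, the fixed set is $\Pi_f$-invariant, so it contains $\Tree$. This contradicts the description of arc stabilizers. Thus the union of the axes of $\N_f$ is a nonempty $\Pi_f$-invariant subtree \cite{cm}, and it equals $\Tree$.
\end{proof}

\begin{proposition}\label{many}
If $|B-A|=1$ and $f$ has an obstruction, then $\Def$ has infinitely many components.
\end{proposition}
\begin{proof}
Take $g$ as in Lemma~\ref{axis}, and let $\tau\in\Def$. By Proposition~\ref{wall} and invariance, $U(\Def)$ contains none of the points $g^jp$. For $k\ne l$, the segment from $g^kU(\tau)$ to $g^lU(\tau)$ contains a full period of the axis of $g$, and hence one of these points. So $g^k\tau$ and $g^l\tau$ lie in different components.
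\end{proof}

\section{Winding numbers}\label{winding}

\noindent In this section $B=A\cup\{v\}$, and $D$ is a component of $\Def$. We prove that $D$ is a disk.

\subsection{Strict contraction}
\begin{lemma}\label{strict}
\begin{enumerate}
\item If $\xi\ne0$ is tangent to $\Def$, then $\|d\pi(\xi)\|<\|\xi\|$.
\item If $\tau\ne\tau'$ are in $\Def$, then $\dist(\pi\tau,\pi\tau')<\dist(\tau,\tau')$.
\item For each compact $Z\subseteq\Def$ there is $\epsilon>0$ such that $\dist(\pi\tau,\pi\tau')\le\dist(\tau,\tau')-\epsilon$ whenever $\tau\in Z$, $\tau'\in\Def$ and $\dist(\tau,\tau')\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise, some $q\in Q(X,A)$ of norm $1$ has $\langle q,\xi\rangle=\|\xi\|$. Since $d\sigma(\xi)=d\pi(\xi)$, we also have $\langle F_*q,\xi\rangle=\|\xi\|$, with $\|F_*q\|\le1$. The $L^1$ norm on $Q(X,B)$ is strictly convex, so $F_*q=q$. This contradicts Lemma~\ref{rigid}.

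(2) Otherwise $\pi$ and $\sigma$ both map the geodesic from $\tau$ to $\tau'$ isometrically onto the unique geodesic from $\pi\tau$ to $\pi\tau'$. The former then lies in $\Def$, contradicting (1).

(3) Suppose that $\tau_k\in Z$ and $\tau_k'$ violate this with $\epsilon=1/k$. Put $L_k=\dist(\pi\tau_k,\pi\tau_k')$. Choose $\nu_k\in\MF_A$ with $\Ext_{\pi\tau_k}(\nu_k)=1$ and $\Ext_{\pi\tau_k'}(\nu_k)=e^{-2L_k}$. Let $\tau_k''$ be the point at distance $1$ from $\tau_k$ on the geodesic to $\tau_k'$. If $x_k$ is either $\pi\tau_k''$ or $\sigma\tau_k''$, then
\[
\dist(x_k,\pi\tau_k)\le1\quad\text{and}\quad\dist(x_k,\pi\tau_k')\le L_k-1+1/k.
\]
Hence $\Ext_{x_k}(\nu_k)\le e^{-2+2/k}$. Pass to limits $\tau,\tau'',\nu$ along a subsequence. By fact (4), both $\pi\tau''$ and $\sigma\tau''$ are the point at distance $1$ from $\pi\tau$ on the ray contracting $\nu$. So $\tau''\in\Def$, and the pair $\tau,\tau''$ contradicts (2).
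\end{proof}

\subsection{The winding number of a loop}
The fiber of $\pi$ through $\tau$ is the universal cover of $X-A$. Fix a continuous map $\zeta:\T_B\to\C$ that is an orientation-preserving homeomorphism on each fiber. For $\tau,\tau'\in D$, set
\[
\Lambda(\tau,\tau'):=\zeta\bigl((\tau')^{\pi\tau}\bigr)-\zeta(\tau).
\]
By \eqref{transport} and Lemma~\ref{strict}(2), $\Lambda$ vanishes only on the diagonal. Let $\gamma\subseteq D$ be a smooth simple closed curve. For $\tau\in D-\gamma$, let $\wind(\tau)$ be the winding number of $\Lambda(\tau,\gamma)$ about $0$. It is locally constant.

\begin{lemma}\label{jump}
The function $\wind$ changes by $\pm1$ across $\gamma$.
\end{lemma}
\begin{proof}
It suffices to show that $\Lambda(\tau,\cdot)$ has local degree $1$ at $\tau$. Let $s\mapsto\tau_s$ be a holomorphic chart of $D$ at $\tau$, with derivative $\xi$. Represent $d\pi(\xi)$ by its extremal Beltrami differential, and let $\hat\xi$ be the class of that differential in the tangent space of $\T_B$. The vector $\hat\xi$ is a continuous and complex homogeneous function of the base point and of $d\pi(\xi)$. Transport follows such lifts along a Teichm\"uller geodesic, so in local coordinates
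\[
(\tau_s)^{\pi\tau}=\tau+s(\xi-\hat\xi)+o(s).
\]
The vector $\xi-\hat\xi$ is tangent to the fiber. It is nonzero, because $\|\hat\xi\|=\|d\pi(\xi)\|<\|\xi\|$.
\end{proof}

The surface $D$ covers a smooth affine curve $\V\subseteq\W$, which has a finite nonempty set of punctures. Choose a coordinate $s$ at a puncture, and lift the ray $s=e^{-2\pi t}$ to a path $\tau_t$ in $D$.

\begin{lemma}\label{cusp}
For large $t$, we have $\wind(\tau_t)=0$.
\end{lemma}
\begin{proof}
The map $\V\to\M_B$ extends holomorphically to the puncture, sending it to the boundary of the Deligne--Mumford compactification. So there are a nonempty multicurve $\Gamma$ and integers $n_e>0$, for $e\in\Gamma$, with the following property. The marked sphere $X_t$ of $\tau_t$ consists of disjoint necks of moduli $n_et+O(1)$ around the curves $e$, with bounded twisting, and of a remainder that converges to a compact bordered surface.

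For $\tau\in\T_B$, let $J(\tau)$ be the supremum of those $c$ for which $X-B$ contains disjoint annuli of moduli $cn_e$ in the classes $e\in\Gamma$. The function $\frac12\log J$ is $1$-Lipschitz. Given $c<J(\tau)$, choose such annuli with disjoint closures and analytic boundaries. Stretch them affinely onto the necks of $X_t$, and extend to the complement with bounded dilatation. This shows that
\begin{equation}\label{upper}
e^{2\dist(\tau,\tau_t)}\le(1+o(1))\,t/J(\tau).
\end{equation}
By equicontinuity, the estimate is uniform for $\tau\in\gamma$.

In the part of the remainder containing $v$, choose a loop at $v$ that avoids $A$ and is parallel to a boundary curve. There are points of $A$ on both sides of that curve, so the loop has infinite order in $\Pi$. Moving $v$ around it forever gives a path from $\tau_t$ to infinity in the fiber of $\pi$. The necks are not disturbed, so each point $\tau'$ of this path has $J(\tau')\ge t-O(1)$. By \eqref{upper} and Lemma~\ref{strict}(3), for all $\tau\in\gamma$,
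\[
\dist(\tau,\tau')\ge\tfrac12\log\frac{J(\tau')}{J(\tau)}\ge\dist(\tau,\tau_t)-o(1)\ge\dist(\pi\tau,\pi\tau_t)+\epsilon-o(1).
\]
For large $t$, equation \eqref{transport} now shows that the path misses the transport of $\gamma$ to $\pi\tau_t$. So the transported loop does not wind around $\tau_t$.
\end{proof}

\begin{proposition}\label{disk}
If $|B-A|=1$, then every component of $\Def$ is biholomorphic to the unit disk.
\end{proposition}
\begin{proof}
By Lemma~\ref{jump}, every smooth simple closed curve $\gamma$ separates $D$, so $D$ has genus zero. Moreover $\wind\ne0$ on one side $\Omega$ of $\gamma$. Choose punctured disks around the punctures of $\V$ that miss the image of $\gamma$. By Lemma~\ref{cusp}, their preimage in $D$ is disjoint from $\Omega$.

Lift a complete metric from $\V$ to $D$. Each point of $\Omega$ is joined to that preimage by a path of bounded length, and this path must cross $\gamma$. So $\Omega$ is relatively compact, and $\gamma$ bounds a disk. Thus $D$ is simply connected. It is hyperbolic because $\T_B$ is a bounded domain.
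\end{proof}

\section{The proof of Theorem \ref{contractible}}\label{contr}

\noindent In this section $|B-A|$ is arbitrary, and $f$ has no obstruction. By Lemma~\ref{multi}, it has no Thurston multicurve. Define
\[
\delta(\tau):=\dist(\pi\tau,\sigma\tau)\quad\text{and}\quad\Theta(\tau):=\tau^{\sigma\tau}.
\]
The function $\delta$ is $2$-Lipschitz, and its zero set is $\Def$. The map $\Theta$ is continuous and fixes $\Def$ pointwise. It satisfies $\pi\Theta=\sigma$, so
\[
\delta(\Theta\tau)=\dist(\sigma\tau,\sigma\Theta\tau)\le\dist(\tau,\Theta\tau)=\delta(\tau).
\]
We will use $\Theta$ to reach a region in which $\delta$ has a definite gradient.

\subsection{Moduli of curves}
Let $m_\tau(e):=1/\Ext_\tau(e)$, the largest modulus of an annulus in the class $e$. Curves with $m_\tau(e)>1$ are pairwise disjoint. For every essential $\alpha$ in $\P^1-A$,
\begin{equation}\label{moduli}
m_{\pi\tau}(\alpha)=\sum_{[e]=\alpha}m_\tau(e)+O(1),\qquad
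m_{\sigma\tau}(\alpha)=\sum_e t_{\alpha e}\,m_\tau(e)+O(1).
\end{equation}
The sums are over the curves with $m_\tau(e)>1$, and the errors depend only on $d$ and $|B|$. This is the estimate of \cite[Theorem 7.1]{dh}. The lower bounds come from the collar lemma and the Gr\"otzsch inequality. The upper bounds come from cutting an annulus along the circles through the extra marked points.

\begin{lemma}\label{weights}
There are constants $\theta<1$ and $\bar u$ with the following property. Let $\Gamma$ be a multicurve of $A$-essential curves, and let $I$ be the set of their classes. Then there are $u_\alpha\in[1,\bar u]$ such that
\[
\sum_{\alpha\in I}u_\alpha t_{\alpha e}\le\theta\,u_{[e]}\quad\text{for all }e\in\Gamma.
\]
\end{lemma}
\begin{proof}
We use the policy improvement argument of dynamic programming. A selection $s$ of one curve of $\Gamma$ in each class gives a square matrix $T_s$ of spectral radius less than $1$. Only finitely many matrices occur as $\Gamma$ and $s$ vary. Take $\theta<1$ larger than all their spectral radii. The row vectors $u^s=\mathbf 1\sum_{k\ge0}(T_s/\theta)^k$ then have entries in a fixed interval $[1,\bar u]$, and they satisfy $u^s=\mathbf1+u^sT_s/\theta$.

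Choose $s$ so that $u=u^s$ has the largest sum of entries. Suppose that the inequality fails for $e$, and let $s'$ select $e$ in place of the previous curve of its class. Then $u\le\mathbf1+uT_{s'}/\theta$, strictly in one entry. Iterating gives $u\le u^{s'}$, strictly in one entry, which is a contradiction.
\end{proof}

Set $\Delta(\tau):=\sup_\alpha|m_{\sigma\tau}(\alpha)-m_{\pi\tau}(\alpha)|$. This function is bounded on compact sets.

\begin{proposition}\label{increments}
For each $\delta_0$ there is $C_0$ with the following property. If $Z\subseteq\T_B$ is compact and $\delta\le\delta_0$ on $Z$, then $\Delta\le C_0$ on $\Theta^k(Z)$ for some $k$.
\end{proposition}
\begin{proof}
Fix $n$ with $\theta^n\bar u|A|\le1/2$. It suffices to prove that
\begin{equation}\label{ly}
\Delta(\Theta^n\tau)\le\tfrac12\Delta(\tau)+O(1)\quad\text{when }\delta(\tau)\le\delta_0.
\end{equation}
In this proof, implied constants depend only on $f,A,B$ and $\delta_0$.

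Put $\tau_j=\Theta^j\tau$ and $K=e^{2\delta_0}$. Let $\Gamma'$ be the multicurve of curves with $m_\tau(e)>K^{n+1}$. For $0\le j\le n+1$, these curves have $m_{\tau_j}(e)>1$, and all other curves have $m_{\tau_j}(e)=O(1)$. So at these times we may take the sums in \eqref{moduli} over $\Gamma'$. Let $\Gamma$ be the set of $A$-essential curves in $\Gamma'$, and take $I$ and $u$ as in Lemma~\ref{weights}. For $j\le n$, write
\[
\Delta_j(e)=|m_{\tau_{j+1}}(e)-m_{\tau_j}(e)|,\qquad\Delta_j(\alpha)=|m_{\pi\tau_{j+1}}(\alpha)-m_{\pi\tau_j}(\alpha)|.
\]
Then $\Delta(\tau_j)=\sup_\alpha\Delta_j(\alpha)$, and $\Delta_j(\alpha)=O(1)$ for $\alpha\notin I$.

The step from $\tau_j$ to $\tau_{j+1}$ is a Teichm\"uller map whose quadratic differential has poles only in $A$. By Lemma~\ref{flat}, up to a bounded error, $m(e)$ changes by the same amount as the modulus of the flat cylinder in the class $e$. A regular closed geodesic has at least two poles on each side, so there is no such cylinder unless $e$ is $A$-essential. Flat cylinders with the same class $[e]$ are parallel, so their moduli are multiplied by the same factor. In particular, they all grow or all shrink. Therefore
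\[
\Delta_j(e)=O(1)\ \text{ for }e\in\Gamma'-\Gamma,\qquad\sum_{e\in\Gamma,\ [e]=\alpha}\Delta_j(e)=\Delta_j(\alpha)+O(1).
\]
Since $\pi\tau_{j+1}=\sigma\tau_j$, the second formula in \eqref{moduli} gives $\Delta_{j+1}(\alpha)\le\sum_{e\in\Gamma}t_{\alpha e}\Delta_j(e)+O(1)$. Hence
\[
\sum_{\alpha\in I}u_\alpha\Delta_{j+1}(\alpha)\le\theta\sum_{\alpha\in I}u_\alpha\Delta_j(\alpha)+O(1).
\]
Applying this $n$ times proves \eqref{ly}.
\end{proof}

\subsection{A lower bound for the gradient}
Suppose that $\delta(\tau)>0$. Let $h:(X,A)\to(Y,A)$ be the Teichm\"uller map, with dilatation $K$, and with initial and terminal differentials $q$ and $q'$ of norm $1$. In their natural coordinates, $h(x+iy)=\sqrt K\,x+iy/\sqrt K$. The Teichm\"uller distance is $C^1$ off the diagonal, with differential given by $q$ and $q'$ \cite{earle}. So $\delta$ is $C^1$ near $\tau$, and
\[
\|d\delta_\tau\|=\|F_*q'-q\|.
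\]

\begin{proposition}\label{gradient}
For all $\delta_0$ and $C_0$, there is $\epsilon\in(0,1)$ such that $\|d\delta_\tau\|\ge\epsilon$ whenever $0<\delta(\tau)\le\delta_0$ and
\begin{equation}\label{ratio}
m_{\sigma\tau}(\alpha)\ge e^{-\epsilon}m_{\pi\tau}(\alpha)-C_0\quad\text{for all }\alpha.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $\tau_k$ violates this for $\epsilon=1/k$. Pass to a subsequence along which $K_k\to K$ and the maps $F_k:(Y_k,f^{-1}(B))\to(X_k,B)$ converge to an admissible cover $F:Y\to X$ of stable nodal spheres \cite{ham,sel}. If $\Gamma_k$ is the multicurve pinched in $X_k$, then $f^{-1}(\Gamma_k)$ is the one pinched in $Y_k$. We label these curves by the nodes.

We may assume that $q_k\to q$ and $q_k'\to q'$ on every component, away from the nodes and marked points. Then $F_*q'=q$. The limits have at most simple poles, located at limits of points of $A$. A component on which $q$ or $q'$ is nonzero has at least four poles, so it survives when the points outside $A$ are forgotten. The maps $h_k$ are uniformly quasiconformal. So we may assume that they converge to a homeomorphism $h$ from the surviving components of $X$ to those of $Y$. This map takes $q$ to $q'$ by the affine formula above, and it preserves area.

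\smallskip
\noindent\emph{Case 1: $q\ne0$.} The differentials $q$ and $q'$ are nonzero on equally many components, and they have the same total norm. Since $F_*q'=q$, each component $P$ on which $q\ne0$ is covered by exactly one component $P^\sharp$ on which $q'\ne0$, and no norm is lost in pushing forward. If $d_P$ is the degree of $F:P^\sharp\to P$, it follows that
\begin{equation}\label{piece}
F^*q=d_P\,q'\quad\text{on }P^\sharp.
\end{equation}

Fix a large $k$. Its markings identify the components of $X$ and $Y$, with the nodes removed, with the components of $\P^1-\Gamma_k$ and $\P^1-f^{-1}(\Gamma_k)$. Up to isotopy, $F$ then corresponds to $f$, and $h$ corresponds to the identity relative to $A$. The vertical foliations of $q$ define a nonzero $\lambda\in\MF_B$. Every pole of $q$ is a point of $A$ or a node with points of $A$ beyond it. So the unfoliated regions can be collapsed to spines without creating a one-pronged singularity outside $A$, and $\lambda$ is taut.

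Give weight $(Kd_P)^{-1/2}$ to the components of $f^*\lambda$ in $P^\sharp$, and weight $0$ to the others. The sums in condition (1) of Definition~\ref{obs} equal $1/K$. By \eqref{piece}, $\sum w_s\lambda_s$ is $K^{-1/2}$ times the vertical foliation of $q'$, which is the image under $h$ of the vertical foliation of $q$. So condition (2) holds with equality. Thus $\lambda$ is an obstruction, contrary to our hypothesis.

\smallskip
\noindent\emph{Case 2: $q=0$, and hence $q'=0$.} Choose round necks in $X_k$ around the curves $e\in\Gamma_k$, with moduli $m_{\tau_k}(e)+O(1)$. Use their preimages as necks in $Y_k$. In the limit, all the mass of $|q_k|$ and $|q_k'|$ lies in the necks. A neck that is not $A$-essential lies in a disk containing at most one pole, so its mass tends to $0$ by the maximum principle.

The necks in an essential class $\alpha$ fill, up to bounded modulus, a round annulus containing no point of $A$. The differential tends to $0$ at both ends of this annulus. By its Laurent expansion, it equals $c_k\,dz^2/z^2$ up to an error whose norm tends to $0$. So the limiting mass is divided among these necks in proportion to their moduli. The map $h_k$ preserves area, and it matches the annuli of class $\alpha$ in $X_k$ and $Y_k$ up to ends of bounded modulus. Hence these annuli have the same limiting mass $\mu_\alpha$, after passing to a subsequence.

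Let $I=\{\alpha\;|\;\mu_\alpha>0\}$, which is nonempty, and let $\Gamma$ be the set of pinched curves $e$ with $[e]\in I$. Since $\|F_{k*}q_k'-q_k\|\to0$, the limiting mass of each neck of $X_k$ is at most the total limiting mass of its preimages. Both totals over all necks equal $1$, so these are equalities. Thus a neck of $Y_k$ with positive limiting mass covers a curve of $\Gamma$. For $\alpha\in I$, the other necks of $Y_k$ in the class $\alpha$ therefore have modulus $o(m_{\sigma\tau_k}(\alpha))$. With \eqref{moduli} and \eqref{ratio}, this gives
\[
\sum_{e\in\Gamma}t_{\alpha e}\,m_{\tau_k}(e)=(1+o(1))\,m_{\sigma\tau_k}(\alpha)\ge(1-o(1))\sum_{e\in\Gamma,\ [e]=\alpha}m_{\tau_k}(e).
\]
Multiply by the weights $u_\alpha$ of Lemma~\ref{weights} and sum over $I$. We obtain $\theta\ge1-o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{contractible}]
The space $\Def$ is a nonempty manifold. So it suffices to extend each map from a sphere into $\Def$ over the ball. Since $\T_B$ is contractible, there is an extension with values in $\T_B$. Say that $\delta\le\delta_0$ on its image. Take $C_0$ from Proposition~\ref{increments}, and take $\epsilon$ from Proposition~\ref{gradient} for the constants $\delta_0+1$ and $C_0$. On the open set where $\delta>0$ and $\|d\delta\|>\epsilon/2$, a partition of unity gives a smooth vector field $\xi$ with $\|\xi\|\le1$ and $d\delta(\xi)\le-\epsilon/2$.

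Call $\tau$ \emph{good} if $\delta(\tau)\le\delta_0$ and either $\Delta(\tau)\le C_0$ or $\delta(\tau)\le\epsilon/4$. Put $r(\tau)=\frac14\min(\epsilon,\delta(\tau))$. The logarithms of moduli are $2$-Lipschitz. So if $\tau$ is good and $\delta(\tau)>0$, then both \eqref{ratio} and $0<\delta\le\delta_0+1$ hold on the closed ball of radius $r(\tau)$ about $\tau$. We can therefore let $\Psi(\tau)$ be the result of flowing along $\xi$ for time $r(\tau)$. Extend $\Psi$ by the identity on $\Def$. Then $\Psi$ is continuous on the good points, and
\[
\dist(\tau,\Psi\tau)\le\tfrac14\delta(\tau),\qquad\delta(\Psi\tau)\le\delta(\tau)-\tfrac\epsilon8\min(\epsilon,\delta(\tau)).
\]

Compose the extension with a power of $\Theta$ that makes its image good, then with $\Psi$, and repeat. The boundary values do not change. After finitely many rounds, $\delta\le\epsilon/4$ on the image. From then on, iterate $\Psi$ alone. The maximum of $\delta$ decays geometrically, so the maps converge uniformly to an extension with values in $\Def$.
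\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{bicritical} and \ref{poly}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Propositions~\ref{many} and \ref{disk} with Theorem~\ref{contractible}.
\end{proof}

\subsection{Bicritical maps}
Let $f$ be as in Theorem~\ref{bicritical}. It has a periodic critical point $a_0$, so it is not of Latt\`es type. Write $a_j=f^j(a_0)$, with indices modulo $n$. The critical values are $a_1$ and a point $v$. The only preimage of $v$ is the second critical point, so $v\notin A$. Over $\P^1-\{a_1,v\}$, the map $f$ is a cyclic cover of degree $d$.

The next lemma is a form of Bartholdi's theorem \cite{bar} that all branched covers with this portrait are combinatorially equivalent. We include a direct proof.

\begin{lemma}\label{onto}
We have $\Phi_A^B(\ker\Phi_f)=\Mod_A$.
\end{lemma}
\begin{proof}
Placing $a_1$ at infinity identifies $\Mod_A$ with a pure braid group modulo its center. So $\Mod_A$ is generated by the Dehn twists around arcs joining points $a_i$ and $a_j$ with $i,j\ne1$. Represent such an arc in $\P^1-\{v\}$. Pushing it across $v$ if necessary, arrange that $a_{i-1}$ and $a_{j-1}$ lie on different lifts of the arc. The twist around the arc is then an element of $\L_f$. Its lift is a product of twists about $d$ curves, each enclosing at most one point of $A$. So it lies in $\ker\Phi_f$.
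\end{proof}

\begin{proof}[Proof of Theorem~\ref{bicritical}]
Choose $o\notin B$ and $o'\in f^{-1}(o)$. Draw an embedded star with center $o$ and with one arm ending at each $a_j$ for $j\ne1,3$, avoiding the rest of $B$. We can prescribe the preimage of $a_j$ at which the lift of its arm from $o'$ ends. Indeed, consider a curve that encloses only $a_j$ and $v$ and meets the star once, on that arm. A twist about it shifts the endpoint of the lift by one sheet. Arrange that the lifted arm ends at $a_{j-1}$ exactly when $j\equiv2$ or $4$. Both of these arms are present because $n\ge4$.

Let $e$ be the boundary of a thin neighborhood of the star. Let $e'$ be the boundary of the lift of that neighborhood containing $o'$. Then $e'$ covers $e$ with degree $1$, and each of the two curves separates $\{a_1,a_3\}$ from the rest of $A$. So both are $A$-essential, and some element of $\Mod_A$ takes $[e]$ to $[e']$. By Lemma~\ref{onto}, this element is $\Phi_A^B(g)$ for some $g\in\ker\Phi_f$.

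The curve $g(e)$ has class $[e']$. Since $\Phi_f(g)=1$, it also has a lift of degree $1$ in the class $[e']$. So $\{g(e)\}$ is a Thurston multicurve. Lemma~\ref{multi} and Theorem~\ref{main} complete the proof.
\end{proof}

\subsection{Polynomials}
\begin{proof}[Proof of Theorem~\ref{poly}]
Section~\ref{contr} used the absence of obstructions only to exclude Thurston multicurves and to exclude Case 1 of Proposition~\ref{gradient}. We exclude both directly. The first argument is that of Berstein and Levy; see \cite{bfh}. Recall that a polynomial maps each component of the preimage of a bounded disk properly onto that disk, and that these components are disks.

Suppose that $\Gamma$ is a Thurston multicurve with irreducible matrix. For $e\in\Gamma$, let $A_e$ be the set of points of $A$ on the bounded side of $e$, and let $Z_e$ be the set of periodic points in $A_e$. If $t_{[e']e}>0$, then $f(A_{e'})\subseteq A_e$. By irreducibility, each $Z_e$ is nonempty. Since $f$ is injective on periodic points, the sets $Z_e$ all have the same size, and $t_{[e']e}>0$ implies $f(Z_{e'})=Z_e$. So $e$ determines $Z_{e'}$.

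Distinct preimages of a disk are disjoint, so only one preimage of $e$ contributes to the matrix. The matrix is therefore that of a cyclic permutation, with entries $1/\deg$. The invariant set $\bigcup Z_e$ contains a critical point, so one of the degrees exceeds $1$. The spectral radius is then less than $1$, a contradiction.

Now suppose that Case 1 occurs. The map $G=F\circ h$ permutes the components of $X$ on which $q\ne0$. By \eqref{piece},
\[
\ord_zq+2=\deg_zG\cdot(\ord_{G(z)}q+2).
\]
For a point $z$ of such a component, let $A_z$ be the set of points of $A$ at $z$ or beyond it. Call $z$ \emph{infinite} if $\infty\in A_z$. Since $f$ is a polynomial, $G$ sends the infinite point of each component to the infinite point of the next, with full degree. Following these points around a cycle in the displayed formula shows that $d_P=1$ for every $P$.

So $G$ permutes the poles of $q$ that are not infinite. For such a pole $z$, the set $A_z$ is nonempty and lies in a disk that $f$ maps with degree $1$. It therefore contains no critical point, and $f(A_z)\subseteq A_{G(z)}$. This produces a cycle in $A$ without a critical point, contrary to the hypothesis.
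\end{proof}

\appendix
\section{Moduli along Teichm\"uller geodesics}\label{app}

\noindent Let $\tau_t$, for $0\le t\le\delta_0$, be a Teichm\"uller geodesic in $\T_B$, with quadratic differentials $q_t$. For an essential curve $e$ in $\P^1-B$, let $y_t$ be the modulus of the maximal flat cylinder of $q_t$ in $X_t-B$ in the class $e$. Set $y_t=0$ if there is no such cylinder.

\begin{lemma}\label{flat}
We have $m_{\tau_t}(e)-m_{\tau_0}(e)=y_t-y_0+O(1)$, where the error depends only on $\delta_0$ and $|B|$.
\end{lemma}
\begin{proof}
We have $y_t\le m_{\tau_t}(e)$, and moduli change by bounded factors. So we may assume that $m_{\tau_t}(e)$ is large for all $t$. Place two points of $B$ on opposite sides of $e$ at $0$ and $\infty$. Let $b_-$ be the point of $B$ of largest absolute value on the side of $0$, and let $b_+$ be the one of smallest absolute value on the other side. By Teichm\"uller's module theorem, the annulus $R=\{|b_-|<|z|<|b_+|\}$ has modulus $\ell_t=m_{\tau_t}(e)+O(1)$. The function $\ell_t$ is Lipschitz, and it suffices to prove that $\dot\ell_t=\dot y_t+O(1)$ almost everywhere.

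The variational formula for the Beltrami differential $\mu=\bar q_t/|q_t|$ gives
\[
\frac d{dt}\log\frac{b_+}{b_-}=-\frac1\pi\int_\C\frac{(b_+-b_-)\,\mu}{z(z-b_-)(z-b_+)}\,dx\,dy=\frac1\pi\int_R\frac\mu{z^2}\,dx\,dy+O(1).
\]
Write $q_t=Q(z)\,dz^2/z^2$. Then
\[
\dot\ell_t=\frac1{2\pi^2}\operatorname{Re}\int_R\frac{\bar Q}{|Q|}\,\frac{dx\,dy}{|z|^2}+O(1).
\]
The rational function $Q$ has boundedly many zeros and poles $z_j\in\C^*$, and it has no pole in $R$. Cut $R$ along the circles through the zeros. On each resulting annulus, the phase of $Q$ differs from that of a monomial $cz^k$ by $O\bigl(\sum_j\min(|z/z_j|,|z_j/z|)\bigr)$. This error has bounded integral against $dx\,dy/|z|^2$. The monomials with $k\ne0$ contribute nothing, by rotational symmetry. The exponent $k$ increases outward, so $k=0$ on at most one annulus $R_0$. Hence
\[
\dot\ell_t=2\cos(\arg c)\operatorname{mod}R_0+O(1),
\]
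where $c$ is the constant for $R_0$, and the first term is absent if there is no such annulus.

A long flat cylinder in the class $e$ contains, up to bounded modulus, a round annulus about $0$. On it, $Q$ has no zeros and has winding number $0$. So $y_t\le\operatorname{mod}R_0+O(1)$. Conversely, suppose that $R_0$ is long. The period $\omega$ of $\sqrt{q_t}$ around it equals $2\pi i\sqrt c$, with a relative error that is exponentially small in $\operatorname{mod}R_0$. The function $\exp\bigl(\frac{2\pi i}\omega\int\sqrt{q_t}\bigr)$ is univalent on $R_0$ outside collars of bounded modulus, and it exhibits a flat cylinder. So $y_t=\operatorname{mod}R_0+O(1)$.

Finally, $y_t$ is the area of the cylinder divided by $|\omega|^2$. The Teichm\"uller flow preserves the area and acts on $\omega$ by $\mathrm{diag}(e^t,e^{-t})$. Therefore
\[
\dot y_t=-2\cos(\arg\omega^2)\,y_t=2\cos(\arg c)\operatorname{mod}R_0+O(1).\qedhere
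\]
\end{proof}

\begin{thebibliography}{KLS}
\bibitem[Ba]{bar} L. Bartholdi, \emph{Connectedness of a space of branched coverings with a periodic cycle}, arXiv:2204.11130.
\bibitem[BFH]{bfh} B. Bielefeld, Y. Fisher and J. Hubbard, \emph{The classification of critically preperiodic polynomials as dynamical systems}, J. Amer. Math. Soc. 5 (1992).
\bibitem[CM]{cm} M. Culler and J. Morgan, \emph{Group actions on $\mathbb R$-trees}, Proc. London Math. Soc. 55 (1987).
\bibitem[DH]{dh} A. Douady and J. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).
\bibitem[Ea]{earle} C. Earle, \emph{The Teichm\"uller distance is differentiable}, Duke Math. J. 44 (1977).
\bibitem[Ep]{adam} A. Epstein, \emph{Towers of finite type complex analytic maps}, PhD thesis, CUNY, 1993; and \emph{Transversality in holomorphic dynamics}, manuscript.
\bibitem[FLP]{flp} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
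\bibitem[FKS]{fks} T. Firsova, J. Kahn and N. Selinger, \emph{On deformation spaces of quadratic rational maps}, arXiv:1606.00723.
\bibitem[G]{g} F. Gardiner, \emph{Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. 152 (1984).
\bibitem[GM]{gm} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).
\bibitem[HaM]{ham} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).
\bibitem[H]{eko} E. Hironaka, \emph{The augmented deformation space of rational maps}, arXiv:1902.10760.
\bibitem[HK]{hk} E. Hironaka and S. Koch, \emph{A disconnected deformation space of rational maps}, arXiv:1602.07378.
\bibitem[HuM]{hm} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).
\bibitem[KP]{kp} J. Kahn and I. Park, \emph{Puncture-forgetting maps for measured foliations and applications in Teichm\"uller space and complex dynamics}, arXiv:2607.27552.
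\bibitem[Ka]{kap} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem[KLS]{kls} R. Kent, C. Leininger and S. Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).
\bibitem[Ke]{k} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).
\bibitem[R]{rees} M. Rees, \emph{Views of parameter space: Topographer and Resident}, Ast\'erisque 288 (2003).
\bibitem[S]{sel} N. Selinger, \emph{Thurston's pullback map on the augmented Teichm\"uller space and applications}, Invent. Math. 189 (2012).
\end{thebibliography}

\end{document}
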